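\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\allowdisplaybreaks

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\pa}{\partial_t^\alpha}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}

\title{Blow-up Rate and Liouville Theorem for Fully Fractional Parabolic Equations in the Whole Subcritical Range}
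\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the equation $\pa u+\cL u=|u|^{p-1}u$, where $\pa$ is the Marchaud derivative of order $\alpha\in(0,1]$ and $\cL$ is a symmetric, time-independent elliptic operator of order $2s\in(0,2]$. Both main results hold in the whole Sobolev subcritical range $(d-2s)p<d+2s$. First, if $2s\le1+\alpha$, then every finite time blow-up is of type I. The solution may change sign, the kernel of $\cL$ is merely measurable, and the domain is an arbitrary open set. This covers the fully fractional equation with $\alpha=s$ and the fractional heat equation of every order. Second, for $\cL=(-\Delta)^s$ and all $\alpha$ and $s$, the only bounded nonnegative entire solution is zero. The proofs use no monotonicity formula of Giga--Kohn type. They rest on a decay estimate for an energy with tails, and on a quantitative form of the elliptic Liouville theorem.

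\medskip
Mathematics Subject Classification (2020): 35R11; 35K58; 35B44; 35B45; 35B53.

Keywords: Space-time nonlocal parabolic equation; Type I blow-up; Liouville theorem; Measurable kernels; Nonlocal tails.
\end{abstract}

\section{Introduction.}\label{section1}

This paper is concerned with a priori estimates for the superlinear problem
\begin{equation}\label{eq1}
\pa u+\cL u=|u|^{p-1}u\ \text{ in }(T_0,T)\times\Omega,\qquad u=0\ \text{ outside }\Omega,
\end{equation}
where $\Omega\subset\R^d$ is an open set, possibly $\R^d$ itself, $d\ge2$ and $p>1$. For $\alpha\in(0,1)$ the time derivative is that of Marchaud,
\[
\pa u(t)=C_\alpha\int_{-\infty}^t\frac{u(t)-u(\tau)}{(t-\tau)^{1+\alpha}}\dd\tau,\qquad C_\alpha=\frac{\alpha}{\Gamma(1-\alpha)},
\]
and $\partial_t^1=\partial_t$. For $s\in(0,1)$ the operator $\cL$ is associated with the form
\[
\cE(u,\varphi)=\frac12\int_{\R^d}\int_{\R^d}(u(x)-u(y))(\varphi(x)-\varphi(y))K(x,y)\dd x\dd y,
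\]
where $K$ is measurable and symmetric, and $\Lambda^{-1}\le|x-y|^{d+2s}K(x,y)\le\Lambda$. We also allow $s=1$. In that case $\cE(u,\varphi)=\int a\nabla u\cdot\nabla\varphi\dd x$, with a measurable symmetric matrix $a(x)$ whose eigenvalues lie in $[\Lambda^{-1},\Lambda]$. Throughout, the exponent is Sobolev subcritical:
\begin{equation}\label{sub}
(d-2s)p<d+2s.
\end{equation}

The linear theory of these operators is well developed. H\"older estimates with measurable coefficients were proved by Zacher \cite{Z} for time fractional equations and by Allen, Caffarelli and Vasseur \cite{ACV} for space-time nonlocal ones; see also \cite{KW,KRZ}. Our starting point is the work of Ma, Xiong and Zhang \cite{MXZ}, who gave local versions of the sup bound and of the H\"older estimate, with one tail in space and one in time. For \eqref{eq1} such results reduce regularity to a bound on $u$. Since solutions do blow up, the central question is how large $u$ can be at a given distance from its blow-up time. The function $c\,(T-t)^{-\alpha/(p-1)}$ solves \eqref{eq1} in $\R^d$ for a suitable $c>0$, and a blow-up is said to be of \emph{type I} if it is no faster than this one.

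For the heat equation $\partial_tu-\Delta u=|u|^{p-1}u$ the question has a long history. Giga and Kohn \cite{GK} proved that subcritical blow-up is of type I for nonnegative solutions in convex domains. Giga, Matsui and Sasayama \cite{GMS1,GMS2} removed the sign condition, and Miura, Takahashi and Zhanpeisov \cite{MTZ} recently treated smooth non-convex domains. Bounds that are independent of the solution follow from a parabolic Liouville theorem \cite{PQS}. That theorem was proved by Bidaut-V\'eron \cite{BV} for $p<d(d+2)/(d-1)^2$, and by Quittner first for $(d-2)p<d$ \cite{Q16} and then in the whole subcritical range \cite{Q21}. The results that reach the Sobolev exponent all rely on the monotonicity, or almost monotonicity, of a Gaussian weighted energy.

Much less is known for nonlocal equations, where such a formula is in general not available. For the fractional heat equation, Ferreira and de Pablo \cite{FP} obtained the type I rate for nonnegative solutions when $p<1+2s/d$ or when $u$ increases in time. Deng, Sire, Wei and Wu \cite{DSWW} found a monotonicity formula for $s=\frac12$, and used it to study blow-up for $d\le4$ and $p$ in a part of the subcritical range. For equations with memory we mention the work on the Fujita exponent in \cite{CQW} and on monotonicity of solutions in \cite{CM}. To our knowledge, neither the type I estimate nor the Liouville theorem was known in the whole range \eqref{sub} for any pair $(\alpha,s)\ne(1,1)$.

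In place of the Gaussian we use the weight
\[
\zeta(x)=(1+|x|^2)^{-\frac{d+2s}{4}},
\]
whose square is the weight of the spatial tail. Let $V$ be the closure of $C_c^\infty(\Omega)$ in $H^s(\R^d)$. The adjoint of $\pa$ is
\[
\partial_*^\alpha\varphi(t)=C_\alpha\int_0^\infty\frac{\varphi(t)-\varphi(t+h)}{h^{1+\alpha}}\dd h\quad(\alpha<1),\qquad \partial_*^1=-\partial_t .
\]

\begin{definition}\label{def}
Let $-\infty\le T_0<T\le\infty$. A function $u$ on $(-\infty,T)\times\R^d$ that vanishes outside $\Omega$ is a weak solution to \eqref{eq1} if it is bounded on $(-\infty,t)\times\R^d$ for each $t<T$, if $\zeta u\in L^2_{\rm loc}(T_0,T;V)$, and if
\[
\iint u\,\partial_*^\alpha\varphi\dd x\dd t+\int\cE(u,\varphi)\dd t=\iint|u|^{p-1}u\,\varphi\dd x\dd t
\qquad\text{for all }\varphi\in C_c^\infty((T_0,T)\times\Omega).
\]
\end{definition}

The values of $u$ for $t\le T_0$ form its history. A history that is constant in time gives the Caputo initial value problem, and for $\alpha=1$ the history plays no role. No decay at spatial infinity is required. Our first main result is the following.

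\begin{theorem}\label{thm1}
Assume \eqref{sub} and $2s\le1+\alpha$. Let $u$ be a weak solution to \eqref{eq1} in $(0,T)\times\Omega$ with $T<\infty$. Fix $t_1\in(0,T)$ and let $M=\|u\|_{L^\infty((-\infty,t_1)\times\R^d)}$. Then
\begin{equation}\label{typeI}
\|u(t)\|_{L^\infty(\Omega)}\le C_0(T-t)^{-\frac{\alpha}{p-1}}+C_1\qquad\text{for }0<t<T.
\end{equation}
Here $C_0$ depends only on $d,\alpha,s,p,\Lambda$, and $C_1$ depends in addition on $M,t_1,T$. If $\Omega$ is bounded, then $C_1$ can be chosen to depend on $|\Omega|$ instead of $T$. In particular, global solutions in bounded domains are bounded.
\end{theorem}

The second main result is the optimal Liouville theorem. It needs no relation between $\alpha$ and $s$.

\begin{theorem}\label{thm2}
Let $\alpha,s\in(0,1]$ and assume \eqref{sub}. If $u$ is a bounded nonnegative weak solution to
\begin{equation}\label{eq2}
\pa u+(-\Delta)^su=u^p
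\end{equation}
in $\R\times\R^d$, then $u\equiv0$.
\end{theorem}

\begin{corollary}\label{cor}
Let $\alpha,s\in(0,1]$, assume \eqref{sub}, and let $u\ge0$ be a weak solution to \eqref{eq2} in $(0,T)\times\R^d$ with $T\le\infty$. With $t_1$ and $M$ as above and $C=C(d,\alpha,s,p)$,
\[
\|u(t)\|_{L^\infty}\le2M+C\Big(t_1^{-\frac\alpha{p-1}}+(T-t)^{-\frac\alpha{p-1}}\Big)\qquad\text{for }0<t<T.
\]
If $T=\infty$, then $\|u(t)\|_{L^\infty}\to0$ as $t\to\infty$. If $\alpha=1$, then
$\|u(t)\|_{L^\infty}\le C\big(t^{-\frac1{p-1}}+(T-t)^{-\frac1{p-1}}\big)$.
\end{corollary}

\begin{remark}
The Sobolev exponent cannot be included. For $p=\frac{d+2s}{d-2s}$, a multiple of $(1+|x|^2)^{-(d-2s)/2}$ is a stationary solution to \eqref{eq2}, whatever the value of $\alpha$. For the same $p$ and $\alpha=1$, blow-up that is not of type I occurs in suitable dimensions \cite{Sch,CWZ}.
\end{remark}

\begin{remark}
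The condition $2s\le1+\alpha$ holds whenever $\alpha\ge s$. It therefore covers the orders $\alpha=s$ of \cite{MXZ} and all equations with $\alpha=1$. Because it allows measurable coefficients and arbitrary open sets, Theorem \ref{thm1} appears to be new even for $\alpha=s=1$. The condition is used only in \eqref{flux2}, and we do not know whether it is necessary. For $2s>1+\alpha$ we obtain the type I rate only in the setting of Corollary \ref{cor}.
\end{remark}

Let us describe the two new arguments. Put
\begin{equation}\label{exps}
\beta=\frac{2s}{p-1},\qquad b=\frac{2s}{\alpha},\qquad\kappa=\beta(p+1)-d=2\beta+2s-d .
\end{equation}
Condition \eqref{sub} says precisely that $\kappa>0$. For Theorem \ref{thm1} we show that a scale invariant energy $\Phi$ satisfies
\[
\Phi(\lambda R)\le C\lambda^\kappa\Phi(R)+C_\lambda
\]
with $C$ independent of $\lambda$. Since $\kappa>0$, this inequality can be iterated, and it takes the place of the monotonicity formula. For Theorem \ref{thm2} we use maximal functions to turn the elliptic Liouville theorem into an inequality which bounds a nonnegative function $u$ by its defect $(-\Delta)^su-u^p$. The defect equals $-\pa u$ and is controlled by the dissipation of energy.

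Several ingredients are borrowed. The combination of the energy identity with the $L^2$ identity is classical \cite{CL,GK}, and the memory term in our energy is of the type introduced by Dafermos \cite{Daf}. The fact that the dissipation disappears under subcritical rescaling was exploited by Giga \cite{Giga} and Quittner \cite{Q16}. For $\alpha=s=1$, the integral bound which ends our proof of Theorem \ref{thm2} is the one that Bidaut-V\'eron \cite{BV} obtained for smaller $p$ from a Bochner type identity. The bound for global solutions in Theorem \ref{thm1} is due to Quittner \cite{Q99} for the Laplacian in smooth domains.

Section \ref{section2} contains auxiliary results and the energy inequalities. Theorem \ref{thm1} is proved in Section \ref{section3}, and Theorem \ref{thm2} and Corollary \ref{cor} in Section \ref{section4}.

\section{Preliminaries}\label{section2}

We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and scalar product of $L^2(\R^d)$, and $\|v\|_V^2=\|v\|^2+[v]_s^2$, where $[\,\cdot\,]_s$ is the $H^s$ seminorm. A prime denotes $\partial_t$, and $\widehat w(\xi)$ is the Fourier transform in time. Positive constants $c,C$ depend only on $d,\alpha,s,p,\Lambda$, and further dependence is shown by subscripts.

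If $u$ solves \eqref{eq1}, then the rescaled function with vertex $(t_0,x_0)$,
\begin{equation}\label{scal}
u_R(t,x)=R^\beta u(t_0+R^bt,\,x_0+Rx),
\end{equation}
solves a problem of the same form with the same $\Lambda$. The condition on $\zeta u$ in Definition \ref{def} is preserved, because the quotient of any two translated dilates of $\zeta$ is smooth, bounded and Lipschitz.

\subsection{Auxiliary results}

We first recall the elliptic Liouville theorem. It is needed only in Section \ref{section4}.

\begin{lemma}\label{ellL}{\rm(cf. \cite{GS} for $s=1$ and \cite{CLL} for $s<1$)}
Assume \eqref{sub}. If $U\ge0$ is smooth, $\int U\zeta^2\dd x<\infty$ and $(-\Delta)^sU=U^p$ in $\R^d$, then $U\equiv0$.
\end{lemma}

For $d=2$ and $s=1$ this is the fact that nonnegative superharmonic functions in the plane are constant. The next lemma describes the effect of the weight on the form $\cE$.

\begin{lemma}\label{form}
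The form $\cB(v,\varphi)=\cE(v/\zeta,\zeta\varphi)$ is bounded on $V\times V$. Its symmetric part $\cS$ satisfies
\begin{equation}\label{sym}
|\cS(v,\varphi)-\cE(v,\varphi)|\le C\|v\|\|\varphi\|.
\end{equation}
Let $\cA$ be its antisymmetric part. If $\theta\in(0,1]$, $\theta\ge2-\frac1s$ and $w\in H^1(\R;V)$, then
\begin{equation}\label{flux}
\Big|\int\cA(w,w')\dd t\Big|\le C_\theta\int|\xi|\,\|\widehat w(\xi)\|^{2-\theta}\|\widehat w(\xi)\|_V^\theta\dd\xi .
\end{equation}
\end{lemma}

\begin{proof}
By Plancherel's theorem it suffices to prove \eqref{sym} and
\begin{equation}\label{anti}
|\cA(v,\varphi)|\le C_\theta\big(\|v\|^{1-\theta}\|v\|_V^\theta\|\varphi\|+\|v\|\|\varphi\|^{1-\theta}\|\varphi\|_V^\theta\big).
\end{equation}
If $s=1$, then $\theta=1$. Both bounds follow from the formula
\[
\cB(v,\varphi)=\cE(v,\varphi)-\int(ae\cdot e)v\varphi\dd x+\int ae\cdot(\varphi\nabla v-v\nabla\varphi)\dd x,\qquad e=\nabla\log\zeta\in L^\infty .
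\]
If $s<1$, put $\ell=\log(\zeta(y)/\zeta(x))$. Expanding the product gives
\begin{align*}
\cS(v,\varphi)&=\cE(v,\varphi)-\iint(\cosh\ell-1)\,v(x)\varphi(y)K\dd x\dd y,\\
\cA(v,\varphi)&=-\frac12\iint\sinh\ell\,\big(v(x)\varphi(y)-v(y)\varphi(x)\big)K\dd x\dd y .
\end{align*}
For $|x-y|\ge1$ we have
\[
e^{|\ell|}K\le C|x-y|^{-d-2s}+C(\zeta(x)+\zeta(y))|x-y|^{-\frac d2-s}.
\]
On this region the first kernel is an integrable convolution kernel and the second is Hilbert--Schmidt. Hence the region contributes at most $C\|v\|\|\varphi\|$ to either integral. For $|x-y|<1$ we have $|\ell|\le C|x-y|$, so that $\cosh\ell-1\le C|x-y|^2$. This proves \eqref{sym}.

For the rest of $\cA$, write $v(x)\varphi(y)-v(y)\varphi(x)=(v(x)-v(y))\varphi(y)+v(y)(\varphi(y)-\varphi(x))$. Define $r\in(0,1]$ by $r^s=\|v\|/\|v\|_V$. Since $\|v(\cdot+h)-v\|\le C\|v\|\min\{1,(|h|/r)^s\}$, the first summand contributes at most
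\[
C\|v\|\|\varphi\|\int_0^1\min\{1,(h/r)^s\}h^{-2s}\dd h\le C_\theta\|v\|\|\varphi\|\,r^{-s\theta}.
\]
Here we used $s\theta\ge2s-1$ and $\theta>0$. The second summand is treated in the same way, and \eqref{anti} follows.
\end{proof}

If $u$ solves \eqref{eq1}, then $v=\zeta u$ satisfies
\begin{equation}\label{veq}
(\pa v,\varphi)+\cB(v,\varphi)=(|u|^{p-1}v,\varphi)\qquad\text{for all }\varphi\in V
\end{equation}
in the sense of distributions on $(T_0,T)$. By the following lemma, \eqref{veq} holds for a.e. $t$ and may be tested with $v'(t)$.

\begin{lemma}\label{timereg}
We have $v\in H^1_{\rm loc}(T_0,T;V)$. If $J\Subset J'\Subset(T_0,T)$ are intervals, then $\|v\|_{H^1(J;V)}$ is bounded in terms of $|J|$, $\operatorname{dist}(J,\partial J')$ and the supremum of $|u|$ over $t<\sup J'$.
\end{lemma}

\begin{proof}
By \eqref{sym} there is $C_2$ with $\cS(\varphi,\varphi)+C_2\|\varphi\|^2\ge c\|\varphi\|_V^2$. For $\eta\in C_c^\infty(J')$, the function $w=\eta v$ satisfies $(\pa w,\varphi)+\cB(w,\varphi)+C_2(w,\varphi)=(g,\varphi)$ on $\R$, where
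\[
g(t)=\eta\,(|u|^{p-1}+C_2)v+C_\alpha\int_0^\infty\frac{\eta(t)-\eta(t-h)}{h^{1+\alpha}}\,v(t-h)\dd h .
\]
For $\alpha=1$ the integral term is replaced by $\eta'v$. We take the Fourier transform and test with the complex conjugate of $\widehat w(\xi)$. The real part gives $\|\widehat w\|_V^2\le C\|\widehat g\|\|\widehat w\|$, because $\operatorname{Re}(i\xi)^\alpha\ge0$. The imaginary part then gives $|\xi|^\alpha\|\widehat w\|^2\le C\|\widehat g\|\|\widehat w\|$. Therefore
\[
g\in H^\sigma(\R;L^2)\quad\Longrightarrow\quad w\in H^{\sigma+\alpha}(\R;L^2)\cap H^\sigma(\R;V).
\]

Suppose that $v\in H^\sigma_{\rm loc}(J';L^2)$ for some $\sigma\in[0,1]$. We claim that $g\in H^\sigma(\R;L^2)$. For the first term of $g$, this holds because $|u|^{p-1}u$ is a Lipschitz function of $u$ on bounded sets. In the integral we split $v=\tilde\eta v+(1-\tilde\eta)v$, where $\tilde\eta\in C_c^\infty(J')$ equals $1$ near $\operatorname{supp}\eta$. The part containing $\tilde\eta v$ lies in $H^\sigma$, since $\|\eta-\eta(\cdot-h)\|_{C^1}\le C_\eta\min\{h,1\}$. The other part is smooth and compactly supported in time. This proves the claim. Starting from $\sigma=0$, we reach $\sigma=1$ in finitely many steps, and one more step gives the assertion.
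\end{proof}

We also need a De Giorgi lemma. It is a variant of the local boundedness estimates in \cite{ACV,MXZ}. We include the proof in order to cover all $\alpha$, $s$ and $\Omega$.

\begin{lemma}\label{DG}
For every $k\in(0,1)$ there is $\varepsilon_k>0$ with the following property. Let $u$ solve \eqref{eq1} with $[-2,0]\subset(T_0,T)$, and let $|u|\le2$ for $t<0$. If
$\int_{-2}^0\int_{B_2}u^2\dd x\dd t\le\varepsilon_k$, then $|u|\le k$ a.e. in $(-1,0)\times B_1$.
\end{lemma}

\begin{proof}
Let $r_j=1+2^{-j}$, $Q_j=(-r_j,0)\times B_{r_j}$, $k_j=k(1-2^{-j-1})$ and $A_j=|\{u>k_j\}\cap Q_j|$. Denote by $a_j(t)$ the measure of the slice of this set at time $t$. For $t<0$, let $\psi$ be a smooth cut-off function with $\psi=1$ on $Q_{j+1}$, $\psi=0$ outside $Q_j$ and $|\nabla_{t,x}\psi|\le C2^j$. Put $w=(u-k_j)_+$ and $z=\psi w$. By convexity and since $0\le w\le2$,
\[
\tfrac12\pa z^2\le z\,\pa z\le\psi^2w\,\pa u+C2^jz,\qquad
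\cE(u,\psi^2w)\ge\cE(w,\psi^2w)\ge\cE(z,z)-C4^ja_j .
\]
Testing the equation with $\psi^2w\in V$ therefore gives
\[
\pa\|z\|^2+c\|z\|_V^2\le C4^ja_j\qquad\text{for a.e. }t<0 .
\]
We use this inequality twice. First we integrate it over $(-2,0)$, noting that the first term has nonnegative integral. Then we convolve it with $t_+^{\alpha-1}/\Gamma(\alpha)\in L^{1+\alpha}(0,2)$. The outcome is
\[
\|z\|^2_{L^2(-2,0;V)}+\|z\|^2_{L^{2+2\alpha}(-2,0;L^2)}\le C4^jA_j .
\]
By the Sobolev and H\"older inequalities, $\|z\|^2_{L^r(Q_j)}\le C4^jA_j$ for some $r=r(d,\alpha,s)>2$. Hence $A_{j+1}\le C_k4^{rj}A_j^{r/2}$. Since $A_0\le4\varepsilon_k/k^2$, we get $A_j\to0$ if $\varepsilon_k$ is small. The same argument applies to $-u$.
\end{proof}

\subsection{Energy inequalities with tails}

Let $u$ solve \eqref{eq1} and $v=\zeta u$. For $\alpha<1$ we define the memory and the dissipation by
\[
\cH(t)=\frac{C_\alpha}2\int_{-\infty}^t\frac{\|v(t)-v(\tau)\|^2}{(t-\tau)^{1+\alpha}}\dd\tau,\qquad
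\cD(t)=\frac{(1+\alpha)C_\alpha}2\int_{-\infty}^t\frac{\|v(t)-v(\tau)\|^2}{(t-\tau)^{2+\alpha}}\dd\tau .
\]
For $\alpha=1$ we set $\cH=0$ and $\cD=\|v'\|^2$. Further, let
\begin{gather*}
Y=\|v\|^2,\qquad\cF=\int|u|^{p+1}\zeta^2\dd x,\\
E=\frac12\cS(v,v)+\cH-\frac{\cF}{p+1},\qquad\cN=\|v\|_V^2+\cH+\cF .
\end{gather*}
The quantity $\cN$ contains the tail in space through $\zeta$, and the tail in time through $\cH$. Since $\zeta\in L^2$,
\begin{equation}\label{YF}
Y\le C\cF^{\frac2{p+1}},\qquad|E|\le C\cN .
\end{equation}
For a function $\eta$ of time we write $\Theta_\eta(t)=\int_0^\infty|\eta(t+h)-\eta(t)|^2h^{-2-\alpha}\dd h$ if $\alpha<1$, and $\Theta_\eta=|\eta'|^2$ if $\alpha=1$.

\begin{lemma}\label{energy}
The function $E$ is locally absolutely continuous. There are constants $c_0,\nu>0$ such that, a.e. in $(T_0,T)$,
\begin{gather}
E'+\cD=-\cA(v,v'),\label{en1}\\
c_0\,\cN\le E+\nu\,\pa Y+C.\label{en2}
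\end{gather}
Moreover, if $\eta\in C^1_c(T_0,T)$ and $t_\eta=\max\operatorname{supp}\eta$, then
\begin{gather}
\int\eta^2\cN\dd t\le C_\eta\int_{-\infty}^{t_\eta}\frac{Y+\cF}{(1+|t|)^{1+\alpha}}\dd t,\label{en3}\\
\int|\xi|^{1+\alpha}\|\widehat{\eta v}\|^2\dd\xi\le C\int\eta^2\cD\dd t+C\int\Theta_\eta Y\dd t .\label{en4}
\end{gather}
\end{lemma}

\begin{proof}
We have the identities
\[
(\pa v,v')=\cH'+\cD,\qquad(\pa v,v)=\tfrac12\pa Y+\cH .
\]
They are obvious for $\alpha=1$, and the second one is algebraic for $\alpha<1$. To check the first, restrict the integral defining $\cH$ to $\tau<t-\varepsilon$ and differentiate. The boundary term is a multiple of $\varepsilon^{-1-\alpha}\|v(t)-v(t-\varepsilon)\|^2$. By Lemma \ref{timereg} it tends to zero in $L^1_{\rm loc}$, and the other terms converge in $L^1_{\rm loc}$.

Testing \eqref{veq} with $v'$ now gives \eqref{en1}, and testing with $v$ gives
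\begin{equation}\label{en5}
\tfrac12\pa Y+\cH+\cS(v,v)=\cF .
\end{equation}
Choose $\nu$ with $\frac1{p+1}<2\nu<\frac12$. By \eqref{en5},
\[
E+\nu\,\pa Y=\big(\tfrac12-2\nu\big)\cS(v,v)+(1-2\nu)\cH+\big(2\nu-\tfrac1{p+1}\big)\cF .
\]
Together with \eqref{sym}, \eqref{YF} and Young's inequality this yields \eqref{en2}.

To get \eqref{en3}, multiply \eqref{en5} by $\eta^2$ and integrate. The function $\partial_*^\alpha\eta^2$ vanishes for $t>t_\eta$ and is bounded by $C_\eta(1+|t|)^{-1-\alpha}$.

Finally, \eqref{en4} is the product rule if $\alpha=1$. If $\alpha<1$, its left side is a multiple of
$\iint_{\tau<t}\|(\eta v)(t)-(\eta v)(\tau)\|^2(t-\tau)^{-2-\alpha}\dd\tau\dd t$, and we insert
\[
(\eta v)(t)-(\eta v)(\tau)=\eta(t)(v(t)-v(\tau))+(\eta(t)-\eta(\tau))v(\tau).\qedhere
\]
\end{proof}

\section{Blow-up rate}\label{section3}

In this section we assume $2s\le1+\alpha$. The first lemma carries the energy from an initial interval to a short interval near the final time. The point is that $\delta$ enters only the additive constant.

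\begin{lemma}\label{step}
Let $u$ solve \eqref{eq1} with $[-1,0]\subset(T_0,T)$. Let $\sigma\in(0,\frac12]$, $\delta\in(0,\frac18]$ and $I=(-1,-1+\sigma)$. Then
\[
\int_{-1+\sigma}^{-\delta}\cD\dd t+\frac1\delta\int_{-2\delta}^{-\delta}\cN\dd t\le C_\sigma\int_I\cN\dd t+C_{\sigma,\delta}.
\]
The constant $C_{\sigma,\delta}$ is locally bounded as a function of $\delta$.
\end{lemma}

\begin{proof}
Fix an integer $N\ge\max\{3,\frac{p+1}{p-1}\}$. Let $\psi$ be a nonincreasing $C^2$ function with $\psi=1$ on $(-\infty,-3]$ and $\psi(t)=(-t/3)_+^N$ for $t\ge-2$. Let $\eta_0$ be smooth and nondecreasing, with $\eta_0=0$ on $(-\infty,-1]$ and $\eta_0=1$ on $[-1+\sigma,\infty)$. For $\mu\ge1$ to be chosen, set
\[
\eta(t)=\eta_0(t)e^{-\mu t}\psi(t/\delta),\qquad
\omega=2\mu\eta^2-\eta_0^2e^{-2\mu t}\frac{\mathrm d}{\mathrm dt}\psi^2(t/\delta),\qquad w=\eta v .
\]
Then $\omega\ge2\mu\eta^2$. The function $(\eta^2)'+\omega$ vanishes outside $I$ and is bounded independently of $\delta$.

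\emph{Step 1: the energy flux.} By antisymmetry, $\eta^2\cA(v,v')=\cA(w,w')$. The assumption $2s\le1+\alpha$ says exactly that $\theta=\frac{2\alpha}{1+\alpha}$ is admissible in \eqref{flux}. For this $\theta$, Young's inequality gives
\[
|\xi|\,\|\widehat w\|^{2-\theta}\|\widehat w\|_V^\theta\le\varepsilon|\xi|^{1+\alpha}\|\widehat w\|^2+C_\varepsilon\|\widehat w\|_V^2 .
\]
Using \eqref{en4} and taking $\varepsilon$ small, we obtain
\begin{equation}\label{flux2}
\Big|\int\eta^2\cA(v,v')\dd t\Big|\le\frac12\int\eta^2\cD\dd t+\int\Theta_\eta Y\dd t+C_3\int\eta^2\cN\dd t,
\end{equation}
where $C_3$ does not depend on $\eta$. We now fix $\mu=\max\{1,C_3/c_0\}$, so that $C_3\eta^2\le\frac{c_0}2\omega$.

Multiplying \eqref{en1} by $\eta^2$ and integrating by parts gives
\[
\int\eta^2\cD\dd t+\int\omega E\dd t=\int\big((\eta^2)'+\omega\big)E\dd t-\int\eta^2\cA(v,v')\dd t .
\]
We bound $\int\omega E$ from below by \eqref{en2}, and the right side from above by \eqref{YF} and \eqref{flux2}. Since $\int\omega\le C$, this leads to
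\begin{equation}\label{st1}
\frac12\int\eta^2\cD\dd t+\frac{c_0}2\int\omega\cN\dd t\le C_\sigma\int_I\cN\dd t+\int(\Theta_\eta+\nu\,\partial_*^\alpha\omega)Y\dd t+C .
\end{equation}

\emph{Step 2: the lower order term.} The function $\Theta_\eta+\nu\,\partial_*^\alpha\omega$ vanishes for $t\ge0$.

On $(-1,0)$ we have $|\eta'|\le C_{\sigma,\delta}|t|^{N-1}$ and $|\omega'|\le C_{\sigma,\delta}|t|^{2N-2}$. Both $\Theta_\eta(t)$ and $\partial_*^\alpha\omega(t)$ involve only times later than $t$, so they are bounded there by $C_{\sigma,\delta}|t|^{2N-2}$. Our choice of $N$ gives $2N-2\ge\frac{4N}{p+1}$. Hence, by \eqref{YF},
\[
(\Theta_\eta+\nu\,\partial_*^\alpha\omega)Y\le C_{\sigma,\delta}\big(|t|^{2N}\cF\big)^{\frac2{p+1}}\le\varepsilon|t|^{2N}\cN+C_{\sigma,\delta,\varepsilon}\qquad\text{on }(-1,0).
\]
On $(-1+\sigma,0)$ we have $|t|^{2N}\le C\eta^2\le C\omega$. For small $\varepsilon$, the integral of $\varepsilon|t|^{2N}\cN$ over $(-1,0)$ is therefore at most $\frac{c_0}4\int\omega\cN+\int_I\cN$.

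On $(-\infty,-1)$ the integrand vanishes if $\alpha=1$. If $\alpha<1$, then $\partial_*^\alpha\omega\le0$ there. Moreover $\Theta_\eta(\tau)\le C_\sigma|\tau|^{-2-\alpha}$ for $\tau<-1$, because $\eta(t)\le C_\sigma(t+1)_+$. For every $t\in I$,
\[
\int_{-\infty}^{-1}\frac{Y(\tau)}{|\tau|^{2+\alpha}}\dd\tau\le2Y(t)+2\int_{-\infty}^{-1}\frac{\|v(t)-v(\tau)\|^2}{(t-\tau)^{1+\alpha}}\dd\tau\le C\cN(t).
\]
Averaging over $t\in I$, we see that this region contributes at most $C_\sigma\int_I\cN$.

Inserting these bounds into \eqref{st1} gives $\int\eta^2\cD+\int\omega\cN\le C_\sigma\int_I\cN+C_{\sigma,\delta}$. It remains to note that $\eta\ge c$ on $(-1+\sigma,-\delta)$ and $\omega\ge c/\delta$ on $(-2\delta,-\delta)$.
\end{proof}

Given a vertex $(t_0,x_0)$, let $\cN_R$ denote the quantity $\cN$ for the rescaled solution \eqref{scal}, and put
\[
\Phi(R)=\Phi(R;t_0,x_0)=\int_{-1}^{-1/2}\cN_R(t)\dd t .
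\]
We now use subcriticality to bound $\Phi$ by a universal constant at all small scales.

\begin{lemma}\label{morrey}
Under the assumptions of Theorem \ref{thm1} there is $R_1>0$, with $R_1^b\le t_1/2$ and with the same dependence as $C_1$, such that
\[
\Phi(R;t_0,x_0)\le C\qquad\text{for all }R\le R_1,\ t_0\in[t_1,T),\ x_0\in\R^d .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: decay.} We claim that for $\lambda\in(0,1)$,
\begin{equation}\label{comp}
\cN_{\lambda R}(t)\le C\lambda^\kappa\cN_R(\lambda^bt)+C_\lambda .
\end{equation}
We may take $R=1$ and vertex $(0,0)$. By \eqref{exps} and a change of variables, the terms $[v]_s^2$, $\cH$ and $\cF$ for $u_\lambda$ at time $t$ equal $\lambda^\kappa$ times the same terms for $u$ at time $\lambda^bt$, computed with the weight $\zeta(\cdot/\lambda)$ instead of $\zeta$. Now $\zeta(\cdot/\lambda)=\chi\zeta$, where $0\le\chi\le1$ and $|\nabla\chi|\le C/\lambda$. So the change of weight does not increase $\cH$ or $\cF$, while by \eqref{YF}
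\[
[\chi v]_s^2\le2[v]_s^2+C_\lambda Y\le2[v]_s^2+\cF+C_\lambda .
\]
The remaining term of $\cN_\lambda$ is handled by applying $Y\le\cF+C$ to $u_\lambda$. This proves \eqref{comp}.

Let $R^b<t_0$ and $\lambda^b\le\frac14$. We integrate \eqref{comp} over $(-1,-\frac12)$ and apply Lemma \ref{step} to $u_R$ with $\delta=\lambda^b/2$. This gives
\begin{equation}\label{decay}
\Phi(\lambda R)\le C_\sigma\lambda^\kappa\int_{-1}^{-1+\sigma}\cN_R\dd t+C_{\sigma,\lambda}.
\end{equation}
Take $\sigma=\frac12$. Since $\kappa>0$, there is $\lambda_0=\lambda_0(d,\alpha,s,p,\Lambda)\le4^{-1/b}$ such that
\begin{equation}\label{iter}
\Phi(\lambda_0R)\le\tfrac12\Phi(R)+C .
\end{equation}

\emph{Step 2: the initial scale.} Let $R_0^b=t_0-t_1/3$ and $\sigma=t_1/(3T)$. Under the scaling with $R=R_0$, the interval $(-1-\sigma,-1+2\sigma)$ corresponds to a subinterval of $(0,t_1)$. Hence $|u_{R_0}|\le T^{\beta/b}M$ for $t<-1+2\sigma$, and \eqref{en3} gives $\int_{-1}^{-1+\sigma}\cN_{R_0}\le C_{M,t_1,T}$. By \eqref{decay}, $\Phi(\lambda R_0)\le C_{M,t_1,T}$ for all $\lambda\in[\lambda_0^2,\lambda_0]$. Iterating \eqref{iter}, we find
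\[
\Phi(\lambda_0^j\lambda R_0)\le2^{-j}C_{M,t_1,T}+C\qquad\text{for all }j\ge0 .
\]
Since $R_0^b\ge2t_1/3$, the lemma follows, with $R_1$ depending on $M,t_1,T$.

\emph{Step 3: bounded domains.} Let $\Omega$ be bounded. After scaling we may assume $t_1=3$. Lemma \ref{energy} and \eqref{YF} now hold also with $\zeta$ replaced by $1$, with $\cA=0$ and with constants depending on $|\Omega|$. We mark the unweighted quantities by a tilde. By \eqref{en3}, $\widetilde E\le C_{M,|\Omega|}$ at some time in $(\frac12,1)$. By \eqref{en1}, the same bound holds on $(1,T)$.

Let $\phi(t)=((t_0-t)(t-t_0+2))_+$ and let $N$ be as in Lemma \ref{step}. Convexity gives $\partial_*^\alpha\phi^{2N}\le C\phi^{2N-1}$. Multiplying \eqref{en2} by $\phi^{2N}$, we get
\[
c_0\int\phi^{2N}\widetilde\cN\dd t\le C_{M,|\Omega|}+C\int\phi^{2N-1}\widetilde Y\dd t\le C_{M,|\Omega|}+\frac{c_0}2\int\phi^{2N}\widetilde\cN\dd t .
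\]
Since $\zeta$ is bounded and Lipschitz, it follows that $\Phi(1;t_0,x_0)\le C_{M,|\Omega|}$. We conclude as in Step 2, with $R_0=1$ and $\sigma=\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Fix $t_*\in(t_1,T)$ and let $m=\|u\|_{L^\infty((-\infty,t_*)\times\R^d)}$. We may assume $m>2M$. Put $r=m^{-1/\beta}$. We shall find $L=L(d,\alpha,s,p,\Lambda)$ such that the inequalities
\begin{equation}\label{contra}
Lr\le R_1\qquad\text{and}\qquad(Lr)^b\le T-t_*
\end{equation}
cannot both hold. This gives $m\le L^\beta\max\{R_1^{-\beta},(T-t_*)^{-\beta/b}\}$, and \eqref{typeI} follows because $\beta/b=\alpha/(p-1)$.

Suppose that \eqref{contra} holds with $L$ large. Choose a point of density $(t_2,x_2)$ of the set $\{|u|>m/2\}$ with $t_1<t_2<t_*$, and let $U=u_r$ with this vertex. Then $|U|\le1$ for $t<0$, and $|U|>\frac12$ on a subset of $(-1,0)\times B_1$ of positive measure. By Lemma \ref{DG},
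\begin{equation}\label{nontriv}
\int_{-2}^0\int_{B_2}U^2\dd x\dd t>\varepsilon_{1/2}.
\end{equation}
We contradict this by using Lemma \ref{morrey} at two different scales.

First take the radius $Lr$ and the vertex $(t_2+(Lr)^b/4,x_2)$, which is allowed by \eqref{contra}. Lemma \ref{morrey}, followed by Lemma \ref{step} with $\sigma=\frac12$ and $\delta=\frac18$, gives $\int_{-1/2}^{-1/8}\cD\dd t\le C$ for $u_{Lr}$. This integral controls the $H^{(1+\alpha)/2}$ seminorm of $\zeta u_{Lr}$ on $(-\frac12,-\frac18)$, with values in $L^2$. By the Sobolev embedding in one variable, it also controls the $C^{\alpha/2}$ seminorm. In terms of $U$ this reads
\begin{equation}\label{slow}
\int_{B_L}|U(t)-U(t')|^2\dd x\le CL^{-\kappa}|t-t'|^\alpha\qquad\text{for }t,t'\in[-L^b/4,0].
\end{equation}

Next let $\rho\ge2$ satisfy $2\le\rho^b\le L^b/4$, and take the radius $\rho r$ and the vertex $(t_2,x_2)$. By Lemma \ref{morrey} there is $t'\in(-\rho^b,-\rho^b/2)$ with
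\[
\int_{B_\rho}|U(t')|^{p+1}\dd x\le C\rho^{-\kappa}.
\]
Combining this with \eqref{slow}, we obtain
\[
\|U(t)\|_{L^2(B_2)}\le C\rho^{-\frac\kappa{p+1}}+C\rho^sL^{-\frac\kappa2}\qquad\text{for }-2<t<0 .
\]
If we choose first $\rho$ and then $L$ large, this contradicts \eqref{nontriv}. The proof is complete.
\end{proof}

\section{Liouville theorem}\label{section4}

In this section $\cL=(-\Delta)^s$, $\Omega=\R^d$, and $\alpha,s\in(0,1]$ are arbitrary. We begin with a quantitative form of Lemma \ref{ellL}.

\begin{lemma}\label{ellineq}
Assume \eqref{sub} and let $q>p+1$. If $0\le u\in L^\infty(\R^d)$ satisfies $(-\Delta)^su=u^p+g$ in the sense of distributions, then
\[
\int u^q\zeta^2\dd x\le C_q\Big(1+\int|g|^{q/p}\zeta^2\dd x\Big).
\]
\end{lemma}

\begin{proof}
We may assume that the right side is finite. Let $J=\int_0^\infty e^{-t}P_t\dd t$ be the kernel of $(1+(-\Delta)^s)^{-1}$, where $P_t$ is the heat kernel of $(-\Delta)^s$. The function $J$ is positive and radially decreasing, and $\int J=1$. From $P_t(x)\le C\min\{t^{-d/2s},t|x|^{-d-2s}\}$ we see that
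\[
J(x)\le C|x|^{-d-2s},\qquad J\in L^\sigma(\R^d)\ \text{ whenever }1\ge\tfrac1\sigma>1-\tfrac{2s}d .
\]
Put $J_r=r^{-d}J(\cdot/r)$. For $\varphi\in C_c^\infty$, the function $J_r*\varphi$ and its derivatives are $O(\zeta^2)$, so it is an admissible test function. Consequently, at almost every point,
\begin{equation}\label{rep}
u=J_r*\big(u+r^{2s}(u^p+g)\big)\qquad\text{for all }r=2^{-j},\ j\in\mathbb N .
\end{equation}

Define the maximal function
\[
\cM h(x)=\sup_{0<r\le1}\int|h(x+ry)|\zeta^2(y)\dd y .
\]
It is bounded by a constant times the sum of $\zeta^2*|h|$ and the Hardy--Littlewood maximal function of $h$ over radii at most $1$. The values of $\zeta$ on a unit ball are comparable, and $\zeta^2*\zeta^2\le C\zeta^2$. Hence $\cM$ is bounded on $L^\sigma(\zeta^2\dd x)$ for every $\sigma>1$.

We claim that for each $\varepsilon>0$ there is $C_\varepsilon$ such that
\begin{equation}\label{pointwise}
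u\le\varepsilon\big(\cM(u^{p+1})\big)^{\frac1{p+1}}+C_\varepsilon(1+\cM g)^{\frac1p}
\end{equation}
wherever \eqref{rep} holds. The lemma follows by taking the norm of \eqref{pointwise} in $L^q(\zeta^2\dd x)$ and absorbing the first term, which is finite because $u$ is bounded.

Suppose the claim fails for some $\varepsilon$. Then there are pairs $(u_n,g_n)$ that satisfy \eqref{rep} at $x=0$ and violate \eqref{pointwise} there with $C_\varepsilon=n$. In particular $u_n(0)>n$. Choose dyadic $r_n\to0$ with $1\le r_n^\beta u_n(0)<2^\beta$, and set
\[
U_n=r_n^\beta u_n(r_n\,\cdot),\qquad G_n=r_n^{\beta p}g_n(r_n\,\cdot),\qquad h_n=U_n+U_n^p+G_n .
\]
Then $U_n=J*h_n$ almost everywhere and at the origin, and $U_n(0)\ge1$. In the rest of the proof, constants may depend on $\varepsilon$. For $0<r\le1/r_n$ we have
\[
\int U_n^{p+1}(ry)\zeta^2(y)\dd y\le C,\qquad\int|G_n(ry)|\zeta^2(y)\dd y\le Cn^{-p},
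\]
and therefore
\begin{equation}\label{hn}
\int_{B_r}|h_n|\dd y\le Cr^d,\qquad\int_{\R^d\setminus B_r}\frac{|h_n(y)|}{|y|^{d+2s}}\dd y\le Cr^{-2s}.
\end{equation}
For fixed $r$, the sequence $J*(h_n\mathbf 1_{B_r})$ is precompact in $L^1_{\rm loc}$, and it differs from $U_n$ by at most $Cr^{-2s}$ on $B_{r/2}$. So a subsequence of $U_n$ converges in $L^1_{\rm loc}$ to some $U\ge0$. The bound in $L^{p+1}(\zeta^2\dd x)$ passes to $U$, and shows that $h_n\to U+U^p$ in $L^1_{\rm loc}$. By \eqref{hn},
\[
U=J*(U+U^p),\qquad\text{and so}\qquad(-\Delta)^sU=U^p .
\]

If $U\in L^\sigma_{\rm loc}$ with $\sigma\ge p+1$, then Young's inequality gives $U\in L^{\tilde\sigma}_{\rm loc}$ for every $\tilde\sigma\in[1,\infty]$ with $\frac1{\tilde\sigma}>\frac p\sigma-\frac{2s}d$. The gain in $1/\sigma$ is uniform, because $\frac{p-1}{p+1}<\frac{2s}d$ by \eqref{sub}. Thus $U$ is locally bounded, and hence continuous. If $U\not\equiv0$, then $U$ is positive everywhere, and it is smooth by interior Schauder estimates. This is excluded by Lemma \ref{ellL}.

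So $U\equiv0$ and $h_n\to0$ in $L^1_{\rm loc}$. Since $J$ is radially decreasing, \eqref{hn} gives, for fixed $r>1$ and large $n$,
\[
1\le U_n(0)\le\int J|h_n|\dd y\le C\int_{B_{1/r}}J\dd y+C_r\int_{B_r}|h_n|\dd y+Cr^{-2s}.
\]
Letting $n\to\infty$ and then $r\to\infty$, we reach a contradiction.
\end{proof}

For a bounded solution $u\ge0$ to \eqref{eq2} in $\R\times\R^d$ we define
\[
X_\sigma=1+\sup_{t_0\in\R}\int_{t_0-1}^{t_0}\int u^\sigma\zeta^2\dd x\dd t,\qquad\overline{\cD}=\sup_{t_0\in\R}\int_{t_0-1}^{t_0}\cD\dd t .
\]
Both are finite, the second by Lemma \ref{timereg}. We also write $\delta_hu(t)=u(t)-u(t-h)$.

\begin{lemma}\label{diss}
Let $q_1=p+1+\frac{(p-1)(1-\alpha)}{2\alpha}$. Then $\overline{\cD}\le CX_{q_1}$.
\end{lemma}

\begin{proof}
By \eqref{en3}, the integral of $\cN$ over any unit interval is at most $CX_{p+1}$. Fix $\eta\in C_c^\infty(-3,1)$ with $\eta=1$ on $[-2,0]$, and let $w=\eta v$. We multiply \eqref{en1} by $\eta^2$ and use \eqref{flux} with $\theta=1$. Since
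\[
|\xi|\,\|\widehat w\|\|\widehat w\|_V\le\varepsilon|\xi|^{1+\alpha}\|\widehat w\|^2+\varepsilon^{-1}|\xi|^{1-\alpha}\|\widehat w\|_V^2,
\]
inequality \eqref{en4} and a small choice of $\varepsilon$ give
\begin{equation}\label{d1}
\int\eta^2\cD\dd t\le CX_{p+1}+C\int|\xi|^{1-\alpha}\|\widehat w\|_V^2\dd\xi .
\end{equation}
If $\alpha=1$, the last term is at most $CX_{p+1}$, and the lemma follows by translation in time.

Let $\alpha<1$. The last integral in \eqref{d1} is a multiple of $\int_0^\infty h^{\alpha-2}\int\|\delta_hw\|_V^2\dd t\dd h$. It is therefore at most
\[
CX_{p+1}+C\int_0^1h^{\alpha-2}\int\eta^2\|\delta_hv\|_V^2\dd t\dd h .
\]
Put $m=1+\max\{u(t,x),u(t-h,x)\}$. We subtract \eqref{veq} at the times $t$ and $t-h$ and test with $\delta_hv$. By \eqref{sym},
\[
\tfrac12\pa\|\delta_hv\|^2+c\|\delta_hv\|_V^2\le C\int m^{p-1}|\delta_hu|^2\zeta^2\dd x .
\]
As in the proof of \eqref{en3}, this implies
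\[
\int\eta^2\|\delta_hv\|_V^2\dd t\le C\iint\frac{m^{p-1}|\delta_hu|^2\zeta^2}{(1+|t|)^{1+\alpha}}\dd x\dd t .
\]
For any $\varepsilon>0$, since $|\delta_hu|\le m$,
\[
h^{\alpha-2}m^{p-1}|\delta_hu|^2\le\varepsilon h^{-2-\alpha}|\delta_hu|^2+\Psi(h,m),\qquad
\Psi(h,m)=h^{\alpha-2}m^{p+1}\mathbf 1_{\{h^{2\alpha}m^{p-1}>\varepsilon\}} .
\]
After integration, the first term contributes at most $C\varepsilon\overline{\cD}$. For the second we use
\[
\Psi(h,m)\le\Psi(h,1+u(t,x))+\Psi(h,1+u(t-h,x)),\qquad\int_0^\infty\Psi(h,k)\dd h=C_\varepsilon k^{q_1}\quad(k\ge1).
\]
After a shift of the time variable by $h\le1$ in the last summand, these show that $\Psi$ contributes at most $C_\varepsilon X_{q_1}$. Altogether
\[
\int_{-1}^0\cD\dd t\le C\varepsilon\overline{\cD}+C_\varepsilon X_{q_1}.
\]
The same holds on every unit interval, and we conclude by taking $\varepsilon$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
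Let $q_*=p+1+\frac{p-1}\alpha$. By \eqref{exps}, $\beta q_*=d+b+\kappa>d+b$. If $\alpha=1$, we take $q=q_*=2p$. If $\alpha<1$, we choose $q$ with
\[
\max\Big\{2p,\ q_1,\ \frac{d+b}\beta\Big\}<q<q_* .
\]
Put $Z=X_q^{1/q}\ge1$. By H\"older's inequality and Lemma \ref{diss}, $\overline{\cD}+X_2\le CZ^{q_1}$. Define
\[
\vartheta=\frac{2(p-1)}{q-2}\in(0,1],\qquad p_1=\frac{\vartheta q_1}2+1-\vartheta .
\]
Then $\frac pq=\frac\vartheta2+\frac{1-\vartheta}q$. Since $2<q_1<q$, we have $1<p_1<p$.

Fix $t_0$, and let $|\cdot|_\sigma$ be the norm of $L^\sigma((t_0-1,t_0)\times\R^d,\zeta^2\dd x\dd t)$. We claim that
\begin{equation}\label{interp}
|\pa u|_{q/p}\le CZ^{p_1}.
\end{equation}
For $\alpha=1$ this is just the bound on $\overline{\cD}$. Let $\alpha<1$. For $0<h\le1$, Plancherel's theorem and \eqref{en4} give $|\delta_hu|_2^2\le Ch^{1+\alpha}Z^{q_1}$. For all $h>0$ we have $|\delta_hu|_q\le2Z$. By H\"older's inequality,
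\[
|\delta_hu|_{q/p}\le C\min\{h,1\}^{\frac{\vartheta(1+\alpha)}2}Z^{p_1}.
\]
The inequality $q<q_*$ is equivalent to $\frac{\vartheta(1+\alpha)}2>\alpha$. So we can integrate against $h^{-1-\alpha}\dd h$, and \eqref{interp} follows from Minkowski's inequality.

Now apply Lemma \ref{ellineq} at almost every time, with $g=-\pa u(t)$. Integrating over $(t_0-1,t_0)$ and taking the supremum over $t_0$, we get
\[
Z^q\le C+CZ^{qp_1/p}.
\]
Since $p_1<p$ and $Z$ is finite, $Z\le C$ with a constant that is independent of $u$. We apply this bound to the rescaled solutions $u_R$ with vertex $(t_0,0)$, and find
\[
\int_{t_0-R^b}^{t_0}\int_{B_R}u^q\dd x\dd t\le CR^{d+b-\beta q}.
\]
The exponent is negative. Letting $R\to\infty$, we conclude that $u\equiv0$.
\end{proof}

It remains to derive the universal estimates. We follow the doubling argument of \cite{PQS}.

\begin{proof}[Proof of Corollary \ref{cor}]
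Let $U_n\ge0$ be solutions to \eqref{eq2} in $(-n,n)\times\R^d$ that are uniformly bounded, histories included. By Lemma \ref{timereg}, each subsequence has a further subsequence that converges in $L^2_{\rm loc}$ to a bounded entire solution. By Theorem \ref{thm2}, $U_n\to0$ in $L^2_{\rm loc}$. By Lemma \ref{DG} and scaling, the convergence is locally uniform. Applying this to translates in space, we see that
\begin{equation}\label{unif}
\|U_n\|_{L^\infty((-1,0)\times\R^d)}\to0 .
\end{equation}
Put $\gamma=\frac{p-1}\alpha$. By \eqref{unif} and scaling, there is $L=L(d,\alpha,s,p)$ with the following property.
\begin{itemize}
\item[$(*)$] If $u\ge0$ solves \eqref{eq2} for $|t-\tau|<Lm^{-\gamma}$, and $u\le2m$ for $t<\tau+Lm^{-\gamma}$, then $\|u(\tau)\|_{L^\infty}\le m/2$.
\end{itemize}

Let $m(t)=\|u\|_{L^\infty((-\infty,t)\times\R^d)}$. Suppose that $m=m(t)$ satisfies $m>2M$ and $Lm^{-\gamma}\le t_1$. If $t^+=t+Lm^{-\gamma}<T$, then $m(t^+)>2m$. Indeed, otherwise $(*)$ applies to every $\tau\in[t_1,t]$ and gives $m\le\max\{M,m/2\}$.

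We repeat this step starting from $t^+$, and so on. The resulting times stay below $t+Lm^{-\gamma}/(1-2^{-\gamma})$, while the value of $m$ at least doubles at each step. Since $m$ is finite before time $T$, we must have $T-t\le Cm^{-\gamma}$. This proves the first estimate.

If $T=\infty$, then $u$ is bounded by this estimate, and \eqref{unif} applied to time translates of $u$ gives the decay.

Finally, let $\alpha=1$, so that the bound $u\le2m$ in $(*)$ is needed only for $|t-\tau|<Lm^{-\gamma}$. Let $m=\|u(t)\|_{L^\infty}>0$. If $\min\{t,T-t\}>Lm^{-\gamma}$, then $(*)$ provides a time $t'$ with $|t'-t|<Lm^{-\gamma}$ and $\|u(t')\|_{L^\infty}>2m$. Iterating as before, we obtain $\min\{t,T-t\}\le Cm^{-\gamma}$, which is the last assertion.
\end{proof}

\end{document}
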